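\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}

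\begin{document}

\title{The Poisson bracket invariant in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polterovich's Poisson bracket conjecture predicts that a partition of unity with symplectically small supports fails to Poisson commute by an amount independent of the number of functions. It is known on surfaces. We prove it in every dimension for covers by symplectic balls of any closed essential symplectic manifold, in particular of any symplectically aspherical one, with a constant depending only on the dimension. On arbitrary closed symplectic manifolds we prove it for covers by balls that are good covers or have small diameters. A topological hypothesis is needed: on simply connected integral symplectic manifolds of dimension at least four, covers by balls admit no uniform positive lower bound.
\end{abstract}

\maketitle
\tableofcontents

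\section{Introduction and results}

The Poisson bracket invariant $pb(\F)$ of a partition of unity $\F$ was defined by Polterovich \cite{P1}, who showed that it bounds from below the noise of the corresponding quantum measurement. He conjectured an uncertainty principle \cite{P2}: the product of $pb(\F)$ with the symplectic size of the supports should stay away from zero. On surfaces this was proved by Buhovsky--Logunov--Tanny \cite{BLT} and, in positive genus, by Payette \cite{Pa}. Payette's theorem applies to every cover of a surface of positive genus by discs of area at most $c$. In higher dimensions, the bounds obtained from Floer theory deteriorate as the sets overlap more, even for covers by balls.

We extend Payette's theorem to all dimensions. Discs become symplectic balls, and surfaces of positive genus become essential manifolds in the sense of Gromov. This class contains every closed symplectic manifold with $\omega|_{\pi_2(M)}=0$.

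\medskip
\noindent\textsc{Poisson bracket theorem for balls:} Let $(M,\omega)$ be a closed essential symplectic manifold of dimension $2n$. Let $\F$ be a partition of unity subordinate to a finite cover by symplectically embedded balls of capacity at most $c$. Then
\[ pb(\F)\,c\;\ge\;\frac{1}{12n^3}\,. \]

\noindent Nothing is assumed about the number of balls, their overlaps or the distortion of the embeddings. Three further results complete the statement.

\smallskip
(i) The same inequality holds on \emph{every} closed symplectic manifold if the balls form a good cover, or if their diameters lie below a threshold that depends only on the manifold and a Riemannian metric.

\smallskip
(ii) For good covers, the integral estimates of \cite{BLT,Pa,SL} also extend to all dimensions.

\smallskip
(iii) Without any topological hypothesis the inequality is false. On simply connected integral manifolds of dimension at least four, such as $\C P^2$, the left-hand side can be arbitrarily small for each fixed $c$.

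\subsection{Preliminary notions}

Unless stated otherwise, $(M,\omega)$ is a closed connected symplectic manifold of dimension $d=2n$. Covers are finite and open. A \emph{positive collection} subordinate to $\U=\{U_i\}_{i\in I}$, written $\F\prec\U$, is a family $\F=\{f_i\}_{i\in I}$ of smooth functions with $f_i\ge0$, $\supp f_i\subset U_i$ and $\sum_i f_i\ge1$. It is a \emph{partition of unity} if $\sum_i f_i=1$. With $\|\cdot\|$ the supremum norm, set
\[ pb(\F)=\max_{a,b\in[-1,1]^I}\Big\|\Big\{\sum_i a_if_i,\sum_j b_jf_j\Big\}\Big\|,\qquad P_\F=\sum_{i,j\in I}|\{f_i,f_j\}|, \]
and $pb(\U)=\inf_{\F\prec\U}pb(\F)$. Our lower bounds for $pb(\U)$ hold for positive collections and our examples are partitions of unity, so the infimum may be taken over either class. The two quantities above are comparable, as in \cite{BLT}. We use the explicit form
\begin{equation}\label{eq:compare}
pb(\F)\le\|P_\F\|\le 2n\,pb(\F),
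\end{equation}
which is checked in Section~\ref{sec:brackets}.

A \emph{symplectic ball of capacity $c$} is the image of a symplectic embedding of $\{z\in\C^n:\pi|z|^2<c\}$ into $M$. We write $e_H(U)\in[0,\infty]$ for the Hofer displacement energy of $U$, and $e_H(\U)=\max_i e_H(U_i)$. By the energy--capacity inequality \cite{U}, a symplectic ball of capacity $c$ has $e_H\ge c$.

\subsection{Poisson bracket conjectures}

We follow the formulation of \cite{Pa}.

\begin{conjecture}[Polterovich \cite{P2}]\label{conj}
There is $C=C(M,\omega)>0$ such that $pb(\U)\,e_H(\U)\ge C$ for every cover $\U$ by displaceable sets.
\end{conjecture}

The \emph{weak conjecture} asks only for a positive lower bound on $pb(\U)$ that is independent of the cover. Lalonde and Payette \cite{LP} singled out covers by balls. For $c$ below the Gromov width of $M$, they studied
\[ pb_M(c)=\inf\{pb(\U):\U\text{ is a cover by symplectic balls of capacity }c\}. \]
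They pointed out that even the positivity of such infima was unclear beyond surfaces.

\subsection{Main concepts and results}

\begin{definition}
The \textbf{size} of a cover is $c(\U)=\max_i\big(\int_{U_i}\omega^n\big)^{1/n}$.
\end{definition}

For a cover by symplectic balls, $c(\U)$ is the largest of their capacities. On a surface it is the largest area. Recall that the \emph{multiplicity} of a family of sets is the largest number of its members having a common point.

\begin{definition}
A cover $\U$ of $M$ is \textbf{full on} a compact set $K\subset M$ if every finite family of open sets that covers $K$, and whose members each lie in some $U_i$, has multiplicity at least $d+1$. It is \textbf{full} if it is full on $M$.
\end{definition}

\begin{definition}
A cover is \textbf{acyclic} if every intersection of one or more of its members has zero real cohomology in all positive degrees. These intersections need not be connected.
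\end{definition}

Good covers are acyclic. So is any cover of a surface by open discs no two of which cover the surface. Indeed, a simple closed curve in an intersection of such discs bounds a closed disc in each of them. If both sides of the curve occurred, two members would cover the surface. So the curve bounds a disc in the intersection.

Following \cite{Gr}, call $M$ \emph{essential} if the classifying map $M\to K(\pi_1M,1)$ sends $[M]$ to a nonzero integral homology class. This holds whenever some $a\in H^2(M;\R)$ vanishes on $\pi_2(M)$ and has $a^n\neq0$, because such a class is pulled back from $K(\pi_1M,1)$. Examples are tori, products of surfaces of positive genus, all symplectically aspherical manifolds, and their blow-ups.

\begin{proposition}[Full covers]\label{prop:full}
A cover $\U$ is full in each of the following cases.
\begin{enumerate}
\item[(a)] $M$ is essential, and every loop contained in some $U_i$ is contractible in $M$.
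\item[(b)] $\U$ is acyclic.
\item[(c)] There is an embedded cube $[0,1]^d\subset M$ such that no $U_i$ meets two opposite faces. In particular, for each Riemannian metric on $M$ there is $\epsilon_0>0$ such that all covers by sets of diameter less than $\epsilon_0$ are full.
\end{enumerate}
\end{proposition}

Our basic estimate does not involve $\omega$. To a positive collection we associate the measure
\[ m_\F=\sum_{i_1,\dots,i_d\in I}|df_{i_1}\wedge\dots\wedge df_{i_d}|. \]
The next theorem says that a definite amount of this measure lies in a \emph{single} set of the cover.

\begin{theorem}[Jacobian inequality]\label{thm:jac}
If $\U$ is full on $K$ and $\F\prec\U$ is a positive collection, then
\[ \max_{i\in I}\,m_\F(K\cap U_i)\;\ge\;\frac1{(d+1)!}\,. \]
\end{theorem}

Expressing Jacobians through Poisson brackets gives our main result.

\begin{theorem}[Poisson bracket theorem]\label{thm:main}
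Let $\U$ be a full cover of $(M^{2n},\omega)$ and let $\F\prec\U$ be a positive collection. Then
\[ \max_{i\in I}\int_{U_i}P_\F^{\,n}\,\omega^n\;\ge\;(6n^2)^{-n}. \]
Consequently $\|P_\F\|\,c(\U)\ge 1/(6n^2)$ and $pb(\F)\,c(\U)\ge 1/(12n^3)$.
\end{theorem}

For acyclic covers there is a lower bound around every point of $M$.

\begin{theorem}[Star inequality]\label{thm:star}
Let $\U$ be acyclic, let $\F\prec\U$ be a partition of unity, and put $\kappa_n=\frac14(384n^2)^{-n}$. For every $x\in M$,
\[ \sum_{j\,:\,x\in U_j}\int_M f_j\,P_\F^{\,n}\,\omega^n\;\ge\;\kappa_n . \]
Hence, for every nonzero finite positive Borel measure $\mu$ on $M$,
\[ \int_M P_\F^{\,n}\,\omega^n\;\ge\;\kappa_n\,\frac{\mu(M)}{\max_i\mu(U_i)}\,. \]
\end{theorem}

Taking $\mu=\omega^n$ bounds the mean of $P_\F^{\,n}$ from below by $\kappa_n/c(\U)^n$. If there are $m$ points no two of which lie in the same $U_i$, their counting measure gives $\int_M P_\F^{\,n}\omega^n\ge\kappa_n m$. These are the higher-dimensional forms of the two inequalities in the main theorem of \cite{Pa}.

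\subsection{Poisson bracket conjectures in all dimensions}

\begin{corollary}\label{cor:conj}
Let $\U$ be a cover by symplectic balls. Assume that $M$ is essential, or that $\U$ is acyclic, or that the balls have diameter less than $\epsilon_0$. Then
\[ pb(\U)\,e_H(\U)\;\ge\;pb(\U)\,c(\U)\;\ge\;\frac1{12n^3}\,. \]
Moreover, every full cover satisfies the weak conjecture: $pb(\U)\ge\frac1{12n^3}\big(\int_M\omega^n\big)^{-1/n}$.
\end{corollary}

\begin{proof}
Combine Proposition~\ref{prop:full} and Theorem~\ref{thm:main}. For balls we have $c(\U)\le e_H(\U)$, and for any cover we have $c(\U)^n\le\int_M\omega^n$.
\end{proof}

This contains the theorem stated at the beginning. It also determines the order of the Lalonde--Payette function.

\begin{corollary}\label{cor:order}
If $M$ is essential, there is $C=C(M,\omega)$ such that for all small $c>0$,
\[ \frac1{12n^3\,c}\;\le\;pb_M(c)\;\le\;\frac Cc\,. \]
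\end{corollary}

\begin{proof}
Only the upper bound remains, and it is standard. Fix a metric. A finite Darboux atlas gives $\lambda>0$ such that, for small $c$ and $\rho=\lambda\sqrt c$, each metric ball of radius $3\rho$ lies in a symplectic ball of capacity $c$. Around each point of a maximal $\rho$-separated set, take a bump function equal to $1$ on the $\rho$-ball, supported in the $2\rho$-ball, and with gradient $O(1/\rho)$. The supports have bounded multiplicity. After dividing by the sum we get $\sum_i|df_i|=O(1/\rho)$, so $P_\F=O(1/c)$.
\end{proof}

\subsection{Comparison with the literature}

For a cover by $N$ displaceable sets, the methods of Entov--Polterovich--Zapolsky \cite{EPZ,P1} give a lower bound on $pb(\U)\,e_H(\U)$ of order $N^{-2}$. Under various assumptions on the manifold and the sets, $N$ can be replaced by the degree of the cover, that is, the largest number of sets meeting a given one. This is due to Polterovich \cite{P2}, Seyfaddini \cite{Se}, Ishikawa \cite{I}, Tanny \cite{T} and Buhovsky--Tanny \cite{BT}, with covers by balls as a principal case. Corollary~\ref{cor:conj} has no dependence on either number.

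Polterovich and Buhovsky--Tanny also proved $pb(\U)\ge C/\epsilon^2$ for covers by sets of small diameter $\epsilon$, with $C$ depending on the metric (see \cite[Appendix B]{Pa}). Such covers have $c(\U)=O(\epsilon^2)$, so Theorem~\ref{thm:main} implies this bound, and improves it when the sets are long and thin.

On surfaces, displaceable covers reduce to covers by discs of less than half the total area \cite{BLT,Pa}, and these are acyclic. Our theorems therefore recover the two-dimensional conjecture, as well as the lower bound of Shi--Lu \cite{SL}, with worse numerical constants.

The proof of Theorem~\ref{thm:jac} adapts Papasoglu's method of almost minimal separating sets \cite{Pap}, in the form given by Nabutovsky \cite{N}. That method was designed for Guth's theorem on Urysohn width and volumes of metric balls \cite{Gu}, which strengthens Gromov's systolic inequality \cite{Gr}. Here metric balls are replaced by superlevel sets of functions built from $\F$. Hausdorff measures are replaced by measures that count intersections with level sets of the $f_i$, and this way of counting goes back to \cite{BLT} on surfaces. Integrating a star inequality against a measure is Payette's idea \cite{Pa}.

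\subsection{Sharpness of the hypotheses}

Corollary~\ref{cor:order} shows that the dependence on $c$ is optimal. The next result shows that the topological hypotheses cannot be dropped. Call $(M,\omega)$ \emph{integral} if $\omega$ has integral periods.

\begin{theorem}\label{thm:flex}
Let $(M,\omega)$ be simply connected, integral and of dimension at least four. Let $B\subset M$ be a nonempty open set. For every $\epsilon>0$ there is a partition of unity $\F$, subordinate to a finite cover by Hamiltonian images of $B$, with $\|P_\F\|<\epsilon$. In particular $pb_M(c)=0$ for every $c$ below the Gromov width.
\end{theorem}

Taking $B$ to be a small ball shows that on these manifolds Conjecture~\ref{conj} and its weak form fail even for balls. So, beyond dimension two, the conjecture for balls holds on essential manifolds and fails on simply connected integral ones. We do not settle the remaining cases.

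\begin{question}
Let $M$ be inessential, of dimension at least four. Is $\inf_{c}\,c\cdot pb_M(c)=0$?
\end{question}

The proof of Theorem~\ref{thm:flex} uses the Biran--Giroux decomposition \cite{Bi,Gi} and squeezes sets after removing subsets of codimension at least two. The effect of such removals on symplectic embeddings was studied in \cite{Bi,SSVZ,OS}.

\subsection{Structure of the paper}

Section~\ref{sec:proofs} proves Theorem~\ref{thm:jac}, Theorem~\ref{thm:main}, Proposition~\ref{prop:full} and Theorem~\ref{thm:star}, in that order. Section~\ref{sec:sharp} proves Theorem~\ref{thm:flex} and is independent of Section~\ref{sec:proofs}.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Walls}

Fix a positive collection $\F\prec\U$. For $\ii=(i_1,\dots,i_k)\in I^k$ write $df_\ii=df_{i_1}\wedge\dots\wedge df_{i_k}$, with $df_\ii=1$ if $k=0$.

A \emph{$k$-set} is a compact subset of a finite union of closed smooth $k$-dimensional submanifolds of $M$. Thus $d$-sets are arbitrary compact sets, and $0$-sets are finite sets. A smooth $k$-form $\alpha$ on $M$ defines a measure $|\alpha|$ on each $k$-dimensional submanifold. Two such submanifolds have the same tangent space at almost every point of their intersection, with respect to $k$-dimensional Hausdorff measure. So these measures agree on overlaps and define a finite measure $|\alpha|$ on every $k$-set. Put
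\[ m_k=\sum_{\ii\in I^k}|df_\ii|. \]
Then $m_d=m_\F$, and $m_0$ is the counting measure.

Let $Y$ be a $k$-set with $k\ge1$, and let $g\in C^\infty(M)$. By Sard's theorem on each of the submanifolds containing $Y$, the set $Y\cap\{g=t\}$ is a $(k-1)$-set for almost every $t$. Split $Y$ into disjoint Borel pieces, each lying in one submanifold, and apply the coarea formula to each piece. This gives
\begin{equation}\label{eq:coarea}
\int_\R m_{k-1}\big(Y\cap\{g=t\}\big)\,dt=\sum_{\ii\in I^{k-1}}\int_Y|dg\wedge df_\ii|.
\end{equation}

Call a compact set $Z\subset Y$ a \emph{wall} in $Y$ if $Y\setminus Z$ is a disjoint union of sets $O_i\subset U_i$, $i\in I$, that are open in $Y$. Some $O_i$ may be empty, so $Y$ is a wall in itself.

Let $Z$ be a wall, let $g\ge0$ be smooth and supported in some $U_j$, and let $t>0$. Define
\begin{equation}\label{eq:cut}
Z[g,t]=\big(Z\cap\{g\le t\}\big)\cup\big(Y\cap\{g=t\}\big).
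\end{equation}
This is again a wall. Its complement in $Y$ is the disjoint union of the sets $O_i\cap\{g<t\}$ and of $Y\cap\{g>t\}$, and the last set can be merged with the $j$-th one.

\begin{lemma}\label{lem:wall}
Let $Y$ be a $k$-set with $k\ge1$, and let $\delta>0$. There is a $(k-1)$-set $Z$ which is a wall in $Y$ and satisfies
\[ \int_Z g\,dm_{k-1}\;\le\;\sum_{\ii\in I^{k-1}}\int_Y|dg\wedge df_\ii|\;+\;\delta\|g\| \]
for every smooth $g\ge0$ supported in a member of $\U$.
\end{lemma}

\begin{proof}
We first find one wall that is a $(k-1)$-set. Start from $Z=Y$ and apply \eqref{eq:cut} with each $f_i$ in turn, at a generic level $t_i\in(0,1/|I|)$. No point satisfies $f_i\le t_i$ for all $i$, because $\sum_if_i\ge1$. So the resulting wall lies in $\bigcup_i Y\cap\{f_i=t_i\}$, and is a $(k-1)$-set.

Among the walls that are $(k-1)$-sets, choose $Z$ with $m_{k-1}(Z)$ within $\delta$ of the infimum. For almost every $t>0$ the wall $Z[g,t]$ is a $(k-1)$-set, so $m_{k-1}(Z)\le m_{k-1}(Z[g,t])+\delta$. Subtracting $m_{k-1}(Z\cap\{g\le t\})$ gives
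\[ m_{k-1}\big(Z\cap\{g>t\}\big)\le m_{k-1}\big(Y\cap\{g=t\}\big)+\delta. \]
Integrate over $t\in(0,\|g\|)$ and use \eqref{eq:coarea}.
\end{proof}

\subsection{Jacobian inequality}

\begin{proof}[Proof of Theorem~\ref{thm:jac}]
Fix $\delta\in(0,1)$. Applying Lemma~\ref{lem:wall} repeatedly, we obtain
\[ K=Y_d\supset Y_{d-1}\supset\dots\supset Y_0, \]
where $Y_{k-1}$ is the wall that the lemma provides in the $k$-set $Y_k$.

\emph{Step 1 -- The set $Y_0$ is nonempty.} For $1\le k\le d$, write $Y_k\setminus Y_{k-1}=\bigsqcup_i O_{k,i}$ as in the definition of a wall. Using any Riemannian distance, with $\dist(y,\varnothing)=\infty$, put
\[ V_{k,i}=\Big\{y\in U_i:\ \dist(y,O_{k,i})<\dist\Big(y,\bigcup_{j\ne i}O_{k,j}\Big)\Big\}. \]
This set is open in $M$. It contains $O_{k,i}$, because $O_{k,i}$ is open in $Y_k$. For fixed $k$ the sets $V_{k,i}$ are pairwise disjoint, so the whole family has multiplicity at most $d$. It covers $K\setminus Y_0$. Since $\U$ is full on $K$, there is a point $x\in Y_0$.

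\emph{Step 2 -- A weight centred at $x$.} Let $a_i=f_i(x)/\sum_jf_j(x)$. Then $\sum_ia_i=1$ and $a_i\le f_i(x)$. Choose smooth functions $\tau_i:[0,\infty)\to[0,a_i]$ with
\[ \tau_i(0)=0,\qquad 0\le\tau_i'\le1,\qquad \tau_i(a_i)\ge(1-\delta)a_i. \]
Set $u_i=\tau_i\circ f_i$ and $\phi=\sum_iu_i$. Then $u_i$ is supported in $U_i$, $0\le\phi\le1$, and $\phi(x)\ge1-\delta$. Define
\[ A_k=\int_{Y_k}\phi^{\,d+1-k}\,dm_k\qquad(0\le k\le d). \]
At the two ends of this sequence we have
\begin{equation}\label{eq:ends}
A_0\ge(1-\delta)^{d+1},\qquad A_d\le\sum_ia_i\,m_\F(K\cap U_i)\le\max_i m_\F(K\cap U_i).
\end{equation}

\emph{Step 3 -- Comparison of consecutive terms.} Fix $1\le k\le d$ and put $p=d+1-k$. The functions $g_i=u_i\phi^{p}$ are supported in $U_i$, their sum is $\phi^{p+1}$, and $\sum_i\|g_i\|\le1$. We have $dg_i=\phi^p\,du_i+p\,u_i\phi^{p-1}d\phi$. So for any $(k-1)$-form $\alpha$, on any tangent $k$-plane,
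\[ \sum_i|dg_i\wedge\alpha|\;\le\;\phi^p\sum_i|du_i\wedge\alpha|+p\,\phi^p\,|d\phi\wedge\alpha|\;\le\;(p+1)\,\phi^p\sum_i|df_i\wedge\alpha|. \]
Apply the inequality of Lemma~\ref{lem:wall} to each $g_i$, sum over $i$, and use the last estimate with $\alpha=df_\ii$. The result is
\[ A_{k-1}\le(d+2-k)\,A_k+\delta. \]
Hence $A_0\le(d+1)!\,(A_d+d\delta)$. By \eqref{eq:ends},
\[ (1-\delta)^{d+1}\le(d+1)!\,\Big(\max_i m_\F(K\cap U_i)+d\delta\Big). \]
Let $\delta\to0$.
\end{proof}

\subsection{From Jacobians to Poisson brackets}\label{sec:brackets}

We first check \eqref{eq:compare}. Its left half is the triangle inequality. For the right half, fix $y\in M$ and consider the vectors $w_i=(\{f_i,f_j\}(y))_{j\in I}$ in $\ell^1(I)$. They span a subspace of dimension at most $2n$, and $\|\sum_i\pm w_i\|_1\le pb(\F)$ for all choices of signs. An Auerbach basis of this subspace gives at most $2n$ linear functionals $\ell_k$ of norm one such that $\|w\|_1\le\sum_k|\ell_k(w)|$ on it. For each $k$, a suitable choice of signs gives $\sum_i|\ell_k(w_i)|=\ell_k(\sum_i\pm w_i)\le pb(\F)$. Therefore $P_\F(y)=\sum_i\|w_i\|_1\le2n\,pb(\F)$.

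\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Darboux coordinates, the identity $\operatorname{Pf}(A\Omega A^T)=\det A\cdot\operatorname{Pf}\Omega$ gives
\[ df_{i_1}\wedge\dots\wedge df_{i_{2n}}=\pm\operatorname{Pf}\big(\{f_{i_a},f_{i_b}\}\big)_{a,b}\;\frac{\omega^n}{n!}. \]
The Pfaffian has one term for each of the $(2n-1)!!$ pairings of $\{1,\dots,2n\}$. For a fixed pairing, the absolute values of the corresponding terms sum over $\ii\in I^{2n}$ to $P_\F^{\,n}$. Since $(2n-1)!!/n!\le2^{n-1}$, we get $m_\F\le2^{n-1}P_\F^{\,n}\omega^n$. Moreover
\[ 2^{n-1}(2n+1)!=2^{n-1}\prod_{k=2}^{n+1}k(2n+3-k)\le2^{n-1}\big((n+1)(n+2)\big)^n\le(6n^2)^n. \]
The last step is an equality for $n=1$, and follows from $2(n+1)(n+2)\le6n^2$ for $n\ge2$. Thus
\begin{equation}\label{eq:pf}
(d+1)!\;m_\F\;\le\;(6n^2)^n\,P_\F^{\,n}\,\omega^n .
\end{equation}
Theorem~\ref{thm:jac} with $K=M$ now gives the first assertion. The others follow from $\int_{U_i}P_\F^{\,n}\omega^n\le\|P_\F\|^nc(\U)^n$ and \eqref{eq:compare}.
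\end{proof}

\subsection{Full covers}

The arguments of this subsection are classical.

\begin{proof}[Proof of Proposition~\ref{prop:full}]
Suppose that a cover $\V$ of multiplicity at most $d$ refines $\U$.

(a) Passing to components and then to a finite subcover, we may assume that the members of $\V$ are connected. The preimage of each member in the universal cover $\widetilde M$ is a disjoint union of sheets, permuted freely by $\Gamma=\pi_1M$. Let $X$ be the nerve of the cover of $\widetilde M$ by all these sheets. It has dimension at most $d-1$. The vertices of any simplex lie in distinct $\Gamma$-orbits, so $\Gamma$ acts freely on $X$. Lifting a partition of unity subordinate to $\V$ gives an equivariant map $\widetilde M\to X$. Hence the classifying map of $M$ factors, up to homotopy, through $X/\Gamma$. As $H_d(X/\Gamma;\Z)=0$, the manifold is not essential.

(b) We use alternating \v Cech cochains with values in the sheaf of locally constant real functions. By Leray's theorem, the natural map $\check H^d(\U)\to H^d(M;\R)\cong\R$ is an isomorphism. It factors through $\check H^d(\V)$. This group is zero, since no $d+1$ members of $\V$ meet.

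(c) The restriction of $\V$ to the cube contradicts Lebesgue's covering theorem. For the last statement, fix any embedded cube and let $\epsilon_0$ be the least distance between opposite faces.
\end{proof}

\subsection{Star inequality}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Fix $x\in M$. Put $I_x=\{j:x\in U_j\}$, $g=\sum_{j\in I_x}f_j$ and $K=\{g\ge1/4\}$.

\emph{Step 1 -- A modified collection.} Choose a smooth $\psi:[0,1]\to[0,1]$ with $\psi=0$ on $[0,3/10]$, $\psi=1$ on $[1/2,1]$ and $|\psi'|\le6$. Then $s|\psi'(s)|\le3$. Define
\[ (U_i',f_i')=\begin{cases}\big(U_i\cap\{g>1/4\},\ 2\psi(g)f_i\big)&\text{if }i\in I_x,\\ (U_i,\ 2f_i)&\text{if }i\notin I_x.\end{cases} \]
We have $\sum_if_i'=2(g\psi(g)+1-g)\ge1$. So $\F'=\{f_i'\}$ is a positive collection subordinate to the cover $\U'=\{U_i'\}$. For each $(d-1)$-form $\alpha$,
\[ \sum_i|df_i'\wedge\alpha|\le2\sum_i|df_i\wedge\alpha|+2g|\psi'(g)|\,|dg\wedge\alpha|\le8\sum_i|df_i\wedge\alpha|. \]
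Replacing one factor at a time gives $m_{\F'}\le8^dm_\F$.

\emph{Step 2 -- The cover $\U'$ is full on $K$.} Let $\xi$ be an alternating \v Cech $d$-cocycle for $\U$ that represents a nonzero class in $H^d(M;\R)$. The open set $W=\bigcup_{i\notin I_x}U_i$ misses $x$, so $H^d(W;\R)=0$. By Leray's theorem, the restriction of $\xi$ to the family $\{U_i\}_{i\notin I_x}$ is a coboundary. Extend a primitive by zero and subtract its coboundary from $\xi$. We may then assume that $\xi_{i_0\dots i_d}=0$ unless some index lies in $I_x$.

Suppose that a finite family $\V$ of open sets covers $K$, has multiplicity at most $d$, and refines $\U'$. Label each member by an index $i$ such that it lies in $U_i'$. Add the sets $U_i\setminus K$ for $i\notin I_x$, with label $i$. The result is a cover of $M$ refining $\U$. A member with label in $I_x$ lies in $K$, so it meets none of the added sets. Hence any $d+1$ members, one of which has label in $I_x$, have empty intersection. So $\xi$ pulls back to the zero cochain on this refinement, a contradiction.

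\emph{Step 3 -- Conclusion.} By Theorem~\ref{thm:jac}, $m_{\F'}(K)\ge1/(d+1)!$. Therefore
\[ \int_M g\,dm_\F\ge\tfrac14\,m_\F(K)\ge\frac{1}{4\cdot64^n\,(d+1)!}\,. \]
With \eqref{eq:pf}, this is the first inequality of the theorem. Integrating it in $x$ against $\mu$ gives
\[ \kappa_n\,\mu(M)\le\sum_j\mu(U_j)\int_Mf_jP_\F^{\,n}\,\omega^n\le\max_j\mu(U_j)\int_MP_\F^{\,n}\,\omega^n.\qedhere \]
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

We prove Theorem~\ref{thm:flex} in two stages. First we construct a Poisson commuting partition of unity whose supports are thin neighbourhoods of isotropic complexes. Then we subdivide each of its functions, at arbitrarily small cost, into functions whose supports can be moved into $B$.

\subsection{Commuting partitions of unity}

A \emph{graph} in $M$ is a disjoint union of finitely many points, the vertices, and finitely many edges. An edge is an embedded submanifold diffeomorphic to $\R$, each end of which converges to a vertex. An \emph{isotropic complex} is a set $Y$ with a filtration by compact sets
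\[ Y_0\subset Y_1\subset\dots\subset Y_l=Y \]
such that $Y_0$ is a graph and each $Y_k\setminus Y_{k-1}$ is an embedded isotropic submanifold diffeomorphic to $\R^j$ for some $j\ge2$. We call these differences the \emph{cells}.

We use the following theorem of Giroux \cite{Gi}, which builds on Donaldson's hypersurfaces and on Biran's work in the K\"ahler case \cite{Bi}. It combines the results of \cite{Gi} entitled ``Weinstein Complements'' and ``Standard Disk Bundles in Symplectic Manifolds''.

\medskip
\noindent\emph{Fact.} A closed integral symplectic manifold $M$ of positive dimension contains a closed symplectic submanifold $D$ of codimension two and a compact set $S\subset M\setminus D$ with the following properties.
\begin{enumerate}
\item $M\setminus D$ is the interior of a Weinstein domain with skeleton $S$. Thus the Liouville field is gradient-like for a Morse function, and $S$ is the union of the stable manifolds of its finitely many zeros. These are embedded isotropic copies of Euclidean spaces.
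\item $M\setminus S$ is a standard symplectic disc bundle $\pr:M\setminus S\to D$. In particular there is a smooth proper function $r:M\setminus S\to(0,1]$ with $r^{-1}(1)=D$, such that $\{r<1\}=(0,1)\times\Sigma$ and $\omega=d(r\alpha)$ there. Here $\Sigma\to D$ is a principal circle bundle and $\alpha$ is a multiple of a connection form, with $d\alpha=\pr^*(\omega|_D)$.
\end{enumerate}

\medskip
For $u,v\in C^\infty(D)$, property (2) gives
\begin{equation}\label{eq:bundle}
\{r,u\circ\pr\}=0,\qquad\{u\circ\pr,v\circ\pr\}=r^{-1}\{u,v\}_D\circ\pr.
\end{equation}

The set $S$ is an isotropic complex. For the graph, take all the zeros, all the stable manifolds of dimension one, and one nonconstant trajectory in each stable manifold of dimension $j\ge2$. Each of these trajectories converges to a zero at both ends. What remains of a stable manifold of dimension $j\ge2$ is diffeomorphic to $(S^{j-1}\setminus\{\mathrm{pt}\})\times\R\cong\R^j$. Add these cells in order of increasing critical value. Each stage is compact, because a stable manifold accumulates only on stable manifolds of lower critical value.

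If $Y\subset D$ is an isotropic complex and $0<s\le1$, then $Y^s=\pr^{-1}(Y)\cap\{r=s\}$ is an isotropic complex in $M$. This is clear for $s=1$. For $s<1$, the form $\omega$ restricts to $s\pr^*(\omega|_D)$ on the circle bundle $\{r=s\}$, so preimages of isotropic submanifolds are isotropic. The bundle has a smooth section near the graph $Y_0$. Take as new graph the image of $Y_0$ under this section, together with the fibres over the vertices. Over each edge there remains a cell $\R^2$. Then, over each cell $\R^j$ of $Y$ in turn, add the image of a section, followed by its complement $\R^{j+1}$.

\begin{lemma}\label{lem:commuting}
Let $M$ be a closed integral symplectic manifold, possibly disconnected. Let $\OO$ be a family of open sets such that every isotropic complex lies in a member of $\OO$. Then there is a finite partition of unity by pairwise Poisson commuting functions, each supported in a member of $\OO$.
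\end{lemma}

\begin{proof}
We argue by induction on the dimension, the case of dimension zero being trivial. We may treat each component separately. Take $D$ and $S$ as above, and extend $r$ continuously by zero on $S$. Since $S$ is an isotropic complex, $\{r\le r_0\}$ lies in a member of $\OO$ for some $r_0\in(0,1)$.

Let $Y\subset D$ be an isotropic complex. Each $Y^s$ with $s\in[r_0/2,1]$ lies in a member of $\OO$. By compactness there are an open set $O_Y\supset Y$ in $D$ and a number $\delta_Y>0$ with the following property: for every interval $J\subset[r_0/2,1]$ of length at most $\delta_Y$, the set $r^{-1}(J)\cap\pr^{-1}(O_Y)$ lies in a member of $\OO$.

The inductive hypothesis, applied to $D$ and the family $\{O_Y\}$, gives a finite commuting partition of unity $\{u_b\}$ on $D$ with $\supp u_b\subset O_{Y(b)}$. Choose a partition of unity $\chi_0,\dots,\chi_l$ on $[0,1]$ such that $\chi_0$ is supported in $[0,r_0]$, and each other $\chi_k$ is supported in a subinterval of $[r_0/2,1]$ of length at most $\min_b\delta_{Y(b)}$. The functions
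\[ \chi_0(r)\qquad\text{and}\qquad\chi_k(r)\,(u_b\circ\pr)\quad(k\ge1) \]
are constant near $S$, hence smooth. They form the required partition, and they commute by \eqref{eq:bundle}.
\end{proof}

\subsection{Moving isotropic complexes into a small set}

From now on $M$ is simply connected, $\dim M\ge4$, and $B$ is a nonempty open set. The first lemma is an instance of Gromov's $h$-principle for subcritical isotropic embeddings (see \cite{EM}). We give a direct proof.

\begin{lemma}\label{lem:graph}
Every graph $G\subset M$ lies in a Hamiltonian image of $B$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a coordinate ball. Hamiltonian diffeomorphisms act transitively on finite sets of given cardinality, so we may also assume that the vertices lie in $B$. Choose a closed concentric ball $B'\subset B$ that contains the vertices in its interior and has boundary transverse to the edges. Then $A=G\setminus\Int B'$ is a finite disjoint union of compact arcs with endpoints on $\partial B'$.

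The set $M\setminus B'$ is simply connected and $B\setminus B'$ is connected. So the arcs can be homotoped into $B$, keeping them fixed near their endpoints and keeping their interiors outside $B'$. Since $\dim M\ge4$, general position turns this homotopy into a smooth isotopy $\gamma_t:A\to M$ with the same properties.

Suppose first that, for each arc and each $t$,
\begin{equation}\label{eq:flux}
\int\omega(\partial_t\gamma_t,\partial_s\gamma_t)\,ds=0,
\end{equation}
where $s$ parametrizes the arc. Then the integrand has a primitive that vanishes near both endpoints. Hence there are functions $H_t$ on $M$, vanishing near $B'$, with $dH_t=-\omega(\partial_t\gamma_t,\cdot)$ along $\gamma_t(A)$. Their Hamiltonian flow fixes $B'$ and induces $\gamma_t$. It therefore moves $G$ into $B$.

It remains to arrange \eqref{eq:flux}. On each arc choose a short stationary segment in $B\setminus B'$. Choose pairwise disjoint Darboux boxes in $B\setminus B'$ around these segments, each meeting the trace of the isotopy only in its segment, and with the segment on the $x_1$-axis. Replace each segment by the curve
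\[ (x_1,y_1,x_2,y_2,\dots)=\big(s,\,0,\,a\beta(s)\cos Ns,\,b\beta(s)\sin Ns,\,0,\dots,0\big), \]
where $\beta$ is a small nonzero bump function and $a,b\in[-1,1]$. This curve is embedded and stays in the box for every $N$. The integral of $\frac12\sum_k(x_kdy_k-y_kdx_k)$ along it is $\frac12abN\int\beta^2$.

First increase $a$ from $0$ to $1$ with $b=0$, which sweeps no symplectic area. Then run $\gamma_t$, and choose $b=b(t)$ on each arc so as to cancel the area swept by that arc up to time $t$. For large $N$ we have $|b(t)|\le1$. The new isotopy satisfies \eqref{eq:flux} and still ends in $B$.
\end{proof}

Fix a Riemannian metric on $M$. For a finite partition of unity $\GG=\{g_a\}$ on $M$, put $L(\GG)=\max_M\sum_a|dg_a|$.

\begin{definition}
A compact set $V\subset M$ is \textbf{dispersible} if there are finite partitions of unity $\GG=\{g_a\}$, with $L(\GG)$ arbitrarily small, such that each $V\cap\supp g_a$ lies in a Hamiltonian image of $B$.
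\end{definition}

Closed subsets of dispersible sets are dispersible. So are their Hamiltonian images, since a fixed diffeomorphism changes $L$ by a bounded factor. We also have the following property.

\medskip
\noindent\emph{Iteration.} If there are partitions $\GG=\{g_a\}$, with $L(\GG)$ arbitrarily small, such that each $V\cap\supp g_a$ is dispersible, then $V$ is dispersible.

\medskip
\noindent To see this, take for each $a$ a partition $\GG_a=\{g_{a,b}\}_b$ as in the definition for $V\cap\supp g_a$. The products $g_ag_{a,b}$ form a partition as in the definition for $V$, with $L\le L(\GG)+\max_aL(\GG_a)$.

\begin{lemma}\label{lem:disperse}
Every isotropic complex in $M$ has a dispersible compact neighbourhood.
\end{lemma}

\begin{proof}
For a graph, use Lemma~\ref{lem:graph} and the partition $\{1\}$. By induction on the number of cells, it suffices to treat $Y=Y'\sqcup\sigma$, where $\sigma\cong\R^j$ is a cell and $Y'$ has a dispersible compact neighbourhood $V'$. We shall puncture $\sigma$ and push the rest of it into $V'$. The thickness of the neighbourhood that can be pushed along must not depend on the size of the puncture.

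\emph{Step 1 -- The neighbourhood.} The set $Y\setminus\Int V'$ is a compact subset of $\sigma$. Choose coordinates $q\in\R^j$ on $\sigma$ in which it lies in $\{|q|<2\}$. By the isotropic neighbourhood theorem, there are Darboux coordinates $(q,p,z)\in T^*\R^j\times\C^{n-j}$ near $\{|q|\le6\}\subset\sigma$ in which $\sigma=\{p=0,\ z=0\}$. Write
\[ Q_\rho=\{|q|\le6,\ |p|\le\rho,\ |z|\le\rho\}. \]
Fix $\delta>0$ so small that $Q_\delta$ lies in the chart, meets $Y$ only in $\{p=0,\ z=0\}$, and satisfies $Q_\delta\cap\{|q|\ge2\}\subset\Int V'$. Fix a smooth function $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Put
\[ \rho=\tfrac14\,\delta\,e^{-3\|\kappa'\|},\qquad V=(V'\setminus\Int Q_\delta)\cup Q_\rho. \]
Then $V$ is a compact neighbourhood of $Y$. Finally, fix a cutoff function $\theta(p,z)\in[0,1]$ equal to $1$ on $\{|p|,|z|\le\delta/2\}$ and supported in $\{|p|,|z|<\delta\}$.

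\emph{Step 2 -- Many small punctures.} Let $N\ge2$. Since $j\ge2$, the unit ball of $\R^j$ contains $N^2$ points $w$ at mutual distance at least $1/(2N)$. Fix a bump function $\beta:\R^j\to[0,1]$ equal to $1$ on $\{|q|\le1/8\}$ and supported in $\{|q|<1/4\}$. Put
\[ \chi_w=1-\beta\big(N(q-w)\big)\,\theta(p,z), \]
extended by $1$ outside $Q_\delta$. The functions $1-\chi_w$ have disjoint supports. Hence $\sum_w\chi_w\ge N^2-1$ and $\sum_w|d\chi_w|\le CN$, with $C$ independent of $N$. The functions $g_w=\chi_w/\sum_{w'}\chi_{w'}$ therefore form a partition of unity with
\[ L(\{g_w\})\le\frac{2CN}{N^2-1}, \]
which tends to $0$ as $N\to\infty$. On $Q_\rho\cap\supp g_w$ we have $|q-w|\ge1/(8N)$.

\emph{Step 3 -- Pushing away from a puncture.} Let $v$ be a smooth vector field on $\R^j$ such that
\[ v(q)=\kappa(|q-w|)\,\frac{q-w}{|q-w|}\qquad\text{for }|q-w|\ge\frac1{16N}. \]
The Hamiltonian $\pm\langle p,v(q)\rangle\,\theta(p,z)$ is supported in $\Int Q_\delta$. Choose the sign so that, on $\{|p|,|z|<\delta/2\}$, its flow is
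\[ \dot q=v(q),\qquad\dot p=-Dv(q)^Tp,\qquad\dot z=0. \]
Consider a trajectory that starts in $Q_\rho\cap\supp g_w$. As long as these equations hold, $|q-w|$ is nondecreasing. The matrix $Dv(q)$ is then symmetric, with radial eigenvalue $\kappa'$ and tangential eigenvalues $\kappa/|q-w|\ge0$. Hence $\frac d{dt}|p|^2\le2\|\kappa'\|\,|p|^2$. For $t\le3$ this gives $|p|\le\delta/4$, so the equations remain valid up to time $3$. At that time $|q-w|\ge3$, and so the trajectory lies in $Q_\delta\cap\{|q|\ge2\}\subset V'$.

The flow fixes $V'\setminus\Int Q_\delta$. Its time-$3$ map therefore sends $V\cap\supp g_w$ into $V'$, which shows that $V\cap\supp g_w$ is dispersible. By Step 2 and the iteration property, so is $V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex}}

By Lemma~\ref{lem:disperse}, we may apply Lemma~\ref{lem:commuting} to the family of interiors of dispersible sets. This gives a finite commuting partition of unity $\mathcal H=\{h_b\}$ with dispersible supports. Fix it, and let $\eta>0$. For each $b$ choose a partition of unity $\{g_{b,a}\}_a$ with $L\le\eta$ such that each set $\supp h_b\cap\supp g_{b,a}$ lies in a Hamiltonian image of $B$.

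The functions $f_{b,a}=h_b\,g_{b,a}$ form a partition of unity $\F$ subordinate to a finite cover by such images. We have
\[ df_{b,a}=g_{b,a}\,dh_b+h_b\,dg_{b,a},\qquad\sum_{b,a}g_{b,a}|dh_b|\le L(\mathcal H),\qquad\sum_{b,a}h_b|dg_{b,a}|\le\eta. \]
Let $C$ be a constant such that $|\{u,v\}|\le C|du|\,|dv|$ for all $u,v$. Expand each bracket $\{f_{b,a},f_{b',a'}\}$ into four terms. The term containing $\{h_b,h_{b'}\}$ vanishes. Summing the other three gives
\[ \|P_\F\|\le C\big(2\eta\,L(\mathcal H)+\eta^2\big). \]
Since $\mathcal H$ does not depend on $\eta$, this is less than $\epsilon$ for small $\eta$. \qed

\begin{thebibliography}{SSVZ}

\bibitem[Bi]{Bi} P. Biran, \emph{Lagrangian barriers and symplectic embeddings}, Geom. Funct. Anal. 11 (2001), 407--464.

\bibitem[BLT]{BLT} L. Buhovsky, A. Logunov and S. Tanny, \emph{Poisson brackets of partitions of unity on surfaces}, Comment. Math. Helv. 95 (2020), 247--278.

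\bibitem[BT]{BT} L. Buhovsky and S. Tanny, \emph{A local-to-global inequality for spectral invariants and an energy dichotomy for Floer trajectories}, arXiv:2212.01872.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem[EPZ]{EPZ} M. Entov, L. Polterovich and F. Zapolsky, \emph{Quasi-morphisms and the Poisson bracket}, arXiv:math/0605406.

\bibitem[Gi]{Gi} E. Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, arXiv:1803.05929.

\bibitem[Gr]{Gr} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Gu]{Gu} L. Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017), 195--219.

\bibitem[I]{I} S. Ishikawa, \emph{Spectral invariants of distance functions}, arXiv:1507.02760.

\bibitem[LP]{LP} F. Lalonde and J. Payette, \emph{Smooth covers on symplectic manifolds}, arXiv:1701.05966.

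\bibitem[N]{N} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, arXiv:1909.12225.

\bibitem[OS]{OS} E. Opshtein and F. Schlenk, \emph{Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension $4$}, arXiv:2407.09408.

\bibitem[Pap]{Pap} P. Papasoglu, \emph{Uryson width and volume}, arXiv:1909.03738.

\bibitem[Pa]{Pa} J. Payette, \emph{The Poisson bracket invariant on surfaces}, arXiv:1803.09741.

\bibitem[P1]{P1} L. Polterovich, \emph{Quantum unsharpness and symplectic rigidity}, arXiv:1110.5247.

\bibitem[P2]{P2} L. Polterovich, \emph{Symplectic geometry of quantum noise}, Comm. Math. Phys. 327 (2014), 481--519.

\bibitem[SSVZ]{SSVZ} K. Sackel, A. Song, U. Varolgunes and J. J. Zhu, \emph{On certain quantifications of Gromov's non-squeezing theorem}, arXiv:2105.00586.

\bibitem[Se]{Se} S. Seyfaddini, \emph{Spectral killers and Poisson bracket invariants}, J. Mod. Dyn. 9 (2015), 51--66.

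\bibitem[SL]{SL} K. Shi and G. Lu, \emph{The Poisson bracket invariant for open covers consisting of topological disks on surfaces}, arXiv:1905.07939.

\bibitem[T]{T} S. Tanny, \emph{A max inequality for spectral invariants of disjointly supported Hamiltonians}, arXiv:2102.07487.

\bibitem[U]{U} M. Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. 12 (2010), 457--473.

\end{thebibliography}

\end{document}
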